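\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[margin=1.3in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\isContr}{\mathsf{isContr}}
\newcommand{\isEquiv}{\mathsf{isEquiv}}

\title{Rectifiable Kan fibrations in simplicial sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a constructive version of Voevodsky's model of univalent type theory in
simplicial sets. Its types are the \emph{rectifiable Kan fibrations}: maps with
chosen horn fillers and an operation that turns semisimplicial lifts into
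simplicial ones. Like the effective Kan fibrations of Van den Berg and Faber, they
are local, closed under pushforward and classically correct. In addition, they are
the fibrations of a model structure with the same weak equivalences as the
constructive Kan--Quillen model structure, and they are classified by fibrant
univalent universes. We also show that the change of definition was necessary. For
effective Kan fibrations, closure under retracts, extension to a fibrant base and
the existence of the expected model structure are each equivalent to excluded
middle.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main contribution and motivation}
Voevodsky's model of univalent type theory \cite{KL} interprets dependent types as
Kan fibrations. Its construction is classical, and it cannot be made constructive
as it stands: Bezem, Coquand and Parmann \cite{BCP} showed that closure of Kan
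fibrations under pushforward has no constructive proof.

In response, Van den Berg and Faber \cite{BF} defined the \emph{effective Kan
fibrations}. Their main theorem is that this structured notion is closed under
pushforward, is local, provides horn fillers, and classically describes exactly the
Kan fibrations. They asked whether it is constructively closed under retracts. They
also proposed to build on it an algebraic model structure and a model of homotopy
type theory, with univalent universes as the main difficulty.

We construct a model structure and a model of type theory using a different notion,
that of a \emph{rectifiable Kan fibration} (Definition~\ref{def:rect}). All our
proofs take place in the constructive set theory {\bf CZF}. Throughout, a Kan
fibration is a map with chosen horn fillers, subject to no compatibility conditions.

\begin{mainthm}\label{thm:A}
Rectifiable Kan fibrations form a local notion of fibred structure with the
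following properties.
\begin{enumerate}
\item They are the fibrations of a proper cartesian model structure on simplicial
sets. Its cofibrations are all levelwise decidable monomorphisms, and its weak
equivalences are those of Henry's constructive Kan--Quillen model structure. In
particular, they are closed under retracts.
\item They are closed under pushforward along arbitrary Kan fibrations.
\item They are Kan fibrations. Under excluded middle, every Kan fibration is
rectifiable.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{thm:B}
Let $u_0\in u_1\in\cdots$ be inaccessible sets, all belonging to an inaccessible set
$u_\omega$. There is a model of Martin-L\"of type theory whose contexts are all
simplicial sets and whose types are the $u_\omega$-small rectifiable Kan fibrations.
It has $\Sigma$- and $\Pi$-types with definitional $\beta$- and $\eta$-rules,
identity types with the definitional computation rule, $0$, $1$, sums, natural
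numbers and W-types, all strictly stable under substitution. It satisfies function
extensionality and has a cumulative hierarchy of univalent universes closed under
these type formers.
\end{mainthm}

For the effective Kan fibrations themselves, the questions from \cite{BF} have
negative answers.

\begin{mainthm}\label{thm:C}
The following are equivalent.
\begin{enumerate}[(a)]
\item Excluded middle holds for bounded formulas.
\item Every retract of an effective Kan fibration admits the structure of an
effective Kan fibration.
\item Every effective Kan fibration is a pullback of a Kan fibration whose codomain
is an effective Kan complex.
\item There is a model structure on simplicial sets whose cofibrations are the
levelwise decidable monomorphisms and whose fibrations are the retracts of effective
Kan fibrations.
\end{enumerate}
\end{mainthm}

The algebraic model structure proposed in \cite{BF} would have an underlying model
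structure as in (d). Our counterexample to (c) is small, so it also shows that the
universe of effective Kan fibrations cannot constructively be proved to be an
effective Kan complex (Corollary~\ref{cor:V}).

\subsection{Related work}
Effective Kan fibrations are now known to form the right class of an algebraic weak
factorisation system \cite{BG,BBS}, to give rise to path categories \cite{Ye} and to
be closed under W-types \cite{Tan}. The earlier uniform Kan fibrations of Gambino
and Sattler \cite{GS} are closed under pushforward but are not local
\cite[Appendix D]{BF}. The simplicial model in \cite[Appendix D]{CHS} avoids choice
but uses excluded middle.

Our main input is the constructive Kan--Quillen model structure of Henry \cite{Hen},
reproved by Gambino, Sattler and Szumi\l o \cite{GSS}. In it, only the simplicial
sets with decidable degeneracies are cofibrant. Gambino and Henry \cite{GH} used it
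to obtain a univalent classifying fibration, but with a weak form of $\Pi$-types and
with the coherence problem left open. We keep its weak equivalences and enlarge its
cofibrations so that every object becomes cofibrant.

The method closest to ours is that of Shulman \cite{Shu}, who describes injective
fibrations by a retraction from a cobar construction in order to obtain a local
notion of fibred structure. Coquand, Ruch and Sattler \cite{CRS} developed a
constructive counterpart over cubical models. Sattler \cite{Sat25} (see also
\cite{Coq}) has announced a constructive model of homotopy type theory presenting
$\infty$-groupoids. It is obtained by localising presheaves on finite posets at a
modality related to semisimplicial sets. Our rectifiers adapt these ideas. The
constructive models just mentioned start from a cubical model, whose universe exists
because the interval is tiny. The simplicial interval is not tiny, and we show that
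rectification makes this property unnecessary.

Once the model structure is in place, we follow known arguments for equivalence
extension \cite{KL,CCHM,Sat17}, realignment \cite{OP,Shu}, identity types
\cite{Swa16} and coherence \cite{KL}. Theorem~\ref{thm:C} is in the spirit of Swan's
Brouwerian counterexample in \cite{Swa18}.

\subsection{Rectifiable Kan fibrations}
With horn fillers one can construct lifts by induction on dimension. If degeneracy
is undecidable, the result commutes with face operators but perhaps not with
degeneracy operators. Effective Kan fibrations prevent this by imposing equations on
the fillers. We leave the fillers unconstrained and ask for a second operation, which
repairs such a lift afterwards. Both operations involve only one simplex of the base
at a time, so the resulting notion is local.

\subsection{Summary of contents}
Section~\ref{sec:prelim} recalls what we need from the literature, and
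Section~\ref{sec:pseudo} studies semisimplicial maps. Theorem~\ref{thm:A} is proved
in Section~\ref{sec:rect}, Theorem~\ref{thm:B} in Sections~\ref{sec:univ}
and~\ref{sec:model}, and Theorem~\ref{thm:C} in Section~\ref{sec:lem}.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{AR} for {\bf CZF} and inaccessible sets. As in \cite{Hen,GSS}, a
map with a lifting property comes with an operation choosing the lifts, and our
proofs construct such witnesses from given ones. Simplicial operators act on the
right. We write $f^*$ for pullback along $f$ and $f_*$ for its right adjoint, the
pushforward.

\subsection{Fibred structure}
A \emph{notion of fibred structure} assigns a set of structures to each map,
contravariantly functorially in pullback squares. It is \emph{local} if, for every
$p\colon Y\to X$, restriction is a bijection from the structures on $p$ to the
compatible families of structures on the maps $x^*p$, where $x$ ranges over the
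simplices $\Delta^n\to X$ \cite[Section 2]{BF}.

\subsection{Weak equivalences}
A \emph{cofibration} is a levelwise decidable monomorphism; these are the effective
cofibrations of \cite{BF}. A \emph{Reedy cofibration} is a cofibration such that
degeneracy is decidable for the simplices outside its image. A \emph{trivial Kan
fibration} is a map with chosen lifts against the inclusions
$\partial\Delta^n\to\Delta^n$.

\begin{theo}[{\cite[Theorem 1.1]{Hen}, \cite{GSS}}]\label{thm:henry}
Simplicial sets carry a left and right proper, cartesian model structure whose
cofibrations, fibrations and trivial fibrations are the Reedy cofibrations, the Kan
fibrations and the trivial Kan fibrations.
\end{theo}

A \emph{weak equivalence} is a weak equivalence of this model structure. A map is
also called \emph{acyclic} if it is a weak equivalence.

\begin{lemm}\label{lem:basic}
\begin{enumerate}[(i)]
\item If $f$ is a weak equivalence, then so is $f\times Z$ for every $Z$.
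\item Suppose $i\colon A\to B$ and $r\colon B\to A$ satisfy $ri=1$, and there is a
homotopy $B\times\Delta^1\to B$ between $ir$ and $1$. Then $i$ and $r$ are weak
equivalences.
\end{enumerate}
\end{lemm}
\begin{proof}
(i) Trivial Kan fibrations are closed under products, so we may replace all three
objects by Reedy cofibrant ones. Then $-\times Z$ is left Quillen and Ken Brown's
lemma applies.

(ii) Both inclusions $B\to B\times\Delta^1$ are weak equivalences by (i). Hence so
are the homotopy and $ir$. The map $i$ is a retract of $ir$, and 2-out-of-3 gives the
claim for $r$.
\end{proof}

\subsection{Cofibrations}
Cofibrations are closed under composition, pullback, pushout, retracts and finite
unions. A \emph{cofibrant sieve} is a levelwise decidable subobject
$S\subseteq\Delta^n$. For $f\colon B\to A$, let $M_f$ be the simplicial set whose
$n$-simplices are the triples $(a,S,b)$ with $a\in A_n$, $S$ a cofibrant sieve, and
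$b\colon S\to B$ such that $fb=a|_S$. As in \cite[Section 3]{BF}, the map $f$ factors
as
\begin{equation}\label{eq:fact}
B\xrightarrow{\ \lambda_f\ }M_f\xrightarrow{\ \tau_f\ }A,\qquad
\lambda_f(b)=(fb,\Delta^n,b),\quad \tau_f(a,S,b)=a.
\end{equation}
Since it is decidable whether $S=\Delta^n$, the map $\lambda_f$ is a cofibration.

The map $\tau_f$ has the right lifting property against cofibrations. Indeed, a map
$C\to M_f$ over $A$ amounts to a cofibration $C_0\subseteq C$ together with a map
$C_0\to B$ over $A$. If $C\subseteq D$ is a cofibration, the same data define an
extension to $D$. In particular, $\tau_f$ is a trivial Kan fibration and hence a weak
equivalence.

\section{Pseudo-simplices}\label{sec:pseudo}

A \emph{semisimplicial map} between simplicial sets is a family of functions
$X_n\to Y_n$ commuting with the injective simplicial operators. Such maps correspond
to simplicial maps $QX\to Y$, where
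\[
(QX)_n=\{(\sigma,x)\ :\ \sigma\colon[n]\to[k]\text{ surjective},\ x\in X_k\}.
\]
The action is $(\sigma,x)\cdot\alpha=(\sigma',x\cdot\delta)$, where
$\sigma\alpha=\delta\sigma'$ is the epi-mono factorisation. The identity of $X$
corresponds to the natural map $\eps_X\colon QX\to X$ given by
$\eps_X(\sigma,x)=x\cdot\sigma$.

The next lemma is essentially known; compare \cite[Section 2.2]{Hen} and
\cite[Section 12]{GHSS}.

\begin{lemm}\label{lem:Q}
The functor $Q$ preserves colimits and sends cofibrations to Reedy cofibrations. The
map $\eps_X$ is a weak equivalence for every $X$.
\end{lemm}
\begin{proof}
The first sentence follows from the formula for $(QX)_n$, because $(\sigma,x)$ is
degenerate exactly when $\sigma$ is not an identity. We prove the second in three
steps.

Consider the category with objects $0,\dots,n$, an arrow $e_{ij}\colon i\to j$ for
all $i\le j$, composition $e_{jk}e_{ij}=e_{ik}$, and freely adjoined identities. Its
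nerve is $Q\Delta^n$. The arrows $e_{in}$ form a natural transformation from the
identity functor to the constant functor at $n$. By Lemma~\ref{lem:basic},
$Q\Delta^n\to 1$ is a weak equivalence. So is $\Delta^n\to1$, and hence so is
$\eps_{\Delta^n}$.

A Reedy cofibrant $X$ satisfies the Eilenberg--Zilber lemma \cite[Section 1]{Hen}.
So it is the colimit of its skeleta, and the $n$-skeleton is obtained from the
previous one by attaching a set of copies of $\Delta^n$ along their boundaries.
Induction on dimension and the gluing lemma show that $\eps$ is a weak equivalence on
all finite-dimensional Reedy cofibrant objects. Passing to the colimit gives the
claim for $X$. The two facts about colimits used here are formal consequences of the
model category axioms \cite[Lemma 5.2.6, Corollary 5.1.6]{Hov}.

For arbitrary $X$, take a trivial Kan fibration $t\colon Y\to X$ with $Y$ Reedy
cofibrant. As $QX$ is Reedy cofibrant, $\eps_X$ lifts through $t$. This means that
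$t$ has a semisimplicial section $s$. Then $(\sigma,x)\mapsto(\sigma,sx)$ is a
simplicial section of $Qt$. Hence $\eps_X$ is a retract of
$\eps_X\circ Qt=t\circ\eps_Y$, which is a weak equivalence.
\end{proof}

The functor $Q$ has a right adjoint $E$. An $n$-simplex of $EY$ is a semisimplicial
map $\Delta^n\to Y$, which we call a \emph{pseudo-simplex} of $Y$. Explicitly, it is
a family of simplices $y_\alpha\in Y_k$, indexed by all $\alpha\colon[k]\to[n]$, such
that $y_\alpha\cdot\delta=y_{\alpha\delta}$ for injective $\delta$. The action is
$(y\cdot\alpha)_\beta=y_{\alpha\beta}$. The transpose of $\eps_Y$ is the monomorphism
$\eta_Y\colon Y\to EY$ with $\eta_Y(y)_\alpha=y\cdot\alpha$.

For $p\colon Y\to X$ put
\[
E_XY=X\times_{EX}EY,\qquad \eta_p=(p,\eta_Y)\colon Y\to E_XY.
\]
This construction commutes with pullback in $X$. Given $z\colon Z\to X$, the maps
$Z\to E_XY$ over $z$ correspond to the maps $QZ\to Y$ over $z\eps_Z$.

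\begin{prop}\label{prop:E}
Let $p\colon Y\to X$ be a Kan fibration.
\begin{enumerate}[(i)]
\item The maps $Ep$ and $E_XY\to X$ have the right lifting property against all
acyclic cofibrations.
\item The map $\eta_p$ is a weak equivalence.
\end{enumerate}
\end{prop}
\begin{proof}
(i) If $m$ is an acyclic cofibration, then $Qm$ is an acyclic Reedy cofibration by
Lemma~\ref{lem:Q}. So $Qm$ lifts against $p$, and $m$ lifts against $Ep$. The second
map is a pullback of $Ep$.

(ii) Let $P$ be the mapping path object of $\eta_p$ over $X$. Thus a map $Z\to P$
over $X$ consists of maps $a\colon Z\to Y$ and $h\colon Z\times\Delta^1\to E_XY$ over
$X$ with $h_0=\eta_pa$. Then $\eta_p$ is the composite of the inclusion $Y\to P$ of
constant paths and the evaluation $e\colon P\to E_XY$ at $1$. The first map is a weak
equivalence by Lemma~\ref{lem:basic}, since $\min\colon\Delta^1\times\Delta^1\to
\Delta^1$ contracts paths to their source. We show that $e$ is a trivial Kan
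fibration.

Put $K=\partial\Delta^n$, $L=\Delta^n$ and $J=K\times\Delta^1\cup L\times\{1\}$.
Using $\eps$ and the inclusions at the end $0$, form the pushouts
\[
C=K\sqcup_{QK}QJ,\qquad D=L\sqcup_{QL}Q(L\times\Delta^1).
\]
A lifting problem of $K\to L$ against $e$ transposes to a simplex $L\to X$ together
with a map $C\to Y$ over $X$. A solution is an extension to $D$ over $X$. It
therefore suffices to show that $C\to D$ is an acyclic Reedy cofibration.

This map is a pushout of $K\to L$ followed by a pushout of
$Q(J\cup L\times\{0\})\to Q(L\times\Delta^1)$, so it is a Reedy cofibration. The maps
$QJ\to C$ and $Q(L\times\Delta^1)\to D$ are weak equivalences by left properness. The
map $J\to L\times\Delta^1$ is a weak equivalence, hence so is its image under $Q$.
Now apply 2-out-of-3.
\end{proof}

\section{Rectifiable Kan fibrations}\label{sec:rect}

\subsection{The definition}
Let $p\colon Y\to X$ be a map. A pseudo-simplex $y$ of $Y$ \emph{lies over}
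$x\in X_n$ if $p(y_\alpha)=x\cdot\alpha$ for all $\alpha$. It is \emph{strict on} a
sieve $S\subseteq\Delta^n$ if $y_\alpha\cdot\beta=y_{\alpha\beta}$ for all
$\alpha\in S$ and all $\beta$, injective or not.

\begin{defi}\label{def:rect}
A \emph{rectifier} for $p$ assigns a simplex $\rho(x,y,S)\in Y_n$ over $x$ to every
$x\in X_n$, pseudo-simplex $y$ over $x$ and cofibrant sieve $S$ on which $y$ is
strict, in such a way that
\[
\rho(x,y,S)\cdot\alpha=\rho(x\cdot\alpha,\,y\cdot\alpha,\,\alpha^*S)
\qquad\text{and}\qquad \rho(x,y,\Delta^n)=y_{\mathrm{id}}.
\]
A \emph{rectifiable Kan fibration} is a map equipped with a choice of horn fillers
and a rectifier.
\end{defi}

The triples $(x,y,S)$ are precisely the simplices of $R_p:=M_{\eta_p}$. Write
\[
Y\xrightarrow{\ \lambda\ }R_p\xrightarrow{\ \tau\ }E_XY
\]
for the factorisation \eqref{eq:fact} of $\eta_p$. A rectifier is then the same as a
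retraction of $\lambda$ over $X$.

\begin{prop}\label{prop:char}
A map admits the structure of a rectifiable Kan fibration if and only if it has the
right lifting property against all acyclic cofibrations.
\end{prop}
\begin{proof}
Let $p$ be rectifiable. Both $\tau$ and $E_XY\to X$ have the lifting property, the
latter by Proposition~\ref{prop:E}(i). The rectifier makes $p$ a retract of their
composite, so $p$ has it too.

Conversely, let $p$ have the lifting property. Horn inclusions are acyclic
cofibrations, so $p$ is a Kan fibration. Then $\eta_p=\tau\lambda$ is a weak
equivalence by Proposition~\ref{prop:E}(ii), and so $\lambda$ is an acyclic
cofibration. Lifting $\lambda$ against $p$ gives a rectifier.
\end{proof}

From now on, \emph{fibration} means rectifiable Kan fibration, and \emph{fibrant} is
used accordingly.

\subsection{The model structure}

\begin{theo}\label{thm:model}
The cofibrations, fibrations and weak equivalences form a proper cartesian model
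structure in which every object is cofibrant. The identity functor is a left Quillen
equivalence from the model structure of Theorem~\ref{thm:henry} to this one.
\end{theo}
\begin{proof}
The weak equivalences satisfy 2-out-of-3. All three classes are closed under
retracts, and acyclic cofibrations lift against fibrations, by
Proposition~\ref{prop:char}.

A map that lifts against all cofibrations is both a fibration and a trivial Kan
fibration. So \eqref{eq:fact} factors any map as a cofibration followed by an acyclic
fibration. If $p$ is an acyclic fibration, then $\lambda_p$ is an acyclic
cofibration. It lifts against $p$, which makes $p$ a retract of $\tau_p$. Hence
acyclic fibrations lift against all cofibrations.

For the other factorisation of $f\colon Z\to X$, first use Theorem~\ref{thm:henry} to
write $f=pj$, with $j\colon Z\to Y$ a weak equivalence and $p$ a Kan fibration. By
Proposition~\ref{prop:E}, the map $g=\eta_pj$ is a weak equivalence and $E_XY\to X$
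is a fibration. Therefore, in
\[
Z\xrightarrow{\ \lambda_g\ }M_g\xrightarrow{\ \tau_g\ }E_XY\longrightarrow X,
\]
the first map is an acyclic cofibration and the other two are fibrations.

Every map $\emptyset\to X$ is a cofibration, which implies left properness. Right
properness is inherited from Theorem~\ref{thm:henry}, since fibrations are Kan
fibrations.

The pushout product of cofibrations $A\subseteq B$ and $C\subseteq D$ is the
cofibration $A\times D\cup B\times C\subseteq B\times D$. Suppose $A\subseteq B$ is
acyclic. Then its products with $C$ and $D$ are acyclic cofibrations by
Lemma~\ref{lem:basic}. The map $A\times D\to A\times D\cup B\times C$ is a pushout of
the first of these, so the pushout product is acyclic by 2-out-of-3.

The last claim holds because Reedy cofibrations are cofibrations and the weak
equivalences agree.
\end{proof}

\subsection{$\Pi$-types}

\begin{coro}\label{cor:frob}
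If $f\colon Y\to X$ is a Kan fibration, then $f^*$ preserves cofibrations and acyclic
cofibrations. Hence $f_*$ preserves fibrations and acyclic fibrations.
\end{coro}
\begin{proof}
For $m\colon A\to B$ over $X$, the map $f^*m$ is the pullback of $m$ along the Kan
fibration $f^*B\to B$. Cofibrations are stable under all pullbacks, and weak
equivalences are stable under this one by right properness in
Theorem~\ref{thm:henry}. The claim about $f_*$ follows by adjunction.
\end{proof}

\subsection{Local character and classical correctness}

\begin{prop}\label{prop:local}
Rectifiable Kan fibrations form a local notion of fibred structure.
\end{prop}
\begin{proof}
By a \emph{problem over} $x\in X_n$ we mean a horn over $x$ or a triple $(x,y,S)$ as
in Definition~\ref{def:rect}. If $p'$ is the pullback of $p$ along $f$, then the
problems for $p'$ over $x'$, and their solutions, correspond bijectively to those for
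$p$ over $f(x')$. So structures pull back functorially.

Given compatible structures $s_x$ on the maps $x^*p$, solve a problem over $x$ by
applying $s_x$ to the corresponding problem over the identity of $[n]$. This
definition is forced. Compatibility says that $s_x$ acts over $\alpha$ as
$s_{x\cdot\alpha}$ acts over the identity. Hence the operations just defined pull
back to $s_x$ for every $x$, and they inherit the two rectifier equations from the
$s_x$.
\end{proof}

\begin{prop}\label{prop:classical}
Under excluded middle for bounded formulas, every Kan fibration is rectifiable.
\end{prop}
\begin{proof}
Every cofibration is then a Reedy cofibration, so Theorem~\ref{thm:henry} and
Proposition~\ref{prop:char} apply.
\end{proof}

This completes the proof of Theorem~\ref{thm:A}.

\section{Universes}\label{sec:univ}

\subsection{Extending equivalences}
The following is Voevodsky's argument \cite{KL,Sat17}. We give it in full to show
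that only decidable subobjects occur.

\begin{prop}\label{prop:eep}
Let $m\colon X'\to X$ be a cofibration, $A\to X'$ and $B\to X$ fibrations, and
$w\colon A\to m^*B$ a weak equivalence over $X'$. Put
\[
G=B\times_{m_*m^*B}m_*A .
\]
Then $G\to X$ is a fibration, and the projection $G\to B$ is a weak equivalence whose
pullback along $m$ is isomorphic to $w$.
\end{prop}
\begin{proof}
The claim about the pullback holds because $m^*m_*\cong1$. If $w$ is a composite,
then $G$ can be obtained by applying the construction to the two factors in turn. So
we may assume that $w$ is an acyclic fibration or an acyclic cofibration.

Since $m^*$ preserves cofibrations, $m_*$ preserves acyclic fibrations. In the first
case $G\to B$ is therefore an acyclic fibration, and we are done.

In the second case write $A\subseteq B'\subseteq B$, where $B'=m^*B$. Then $G$
consists of the simplices $b$ of $B$ such that $b\cdot\alpha\in B'$ implies
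$b\cdot\alpha\in A$ for all $\alpha$. It suffices to test the finitely many injective
$\alpha$, so $G\subseteq B$ is a cofibration. Note that $G\cap B'=A$.

Lifting $w$ against $A\to X'$ gives a retraction $r\colon B'\to A$ over $X'$. Next,
lift the acyclic cofibration
$A\times\Delta^1\cup B'\times\partial\Delta^1\subseteq B'\times\Delta^1$ against
$B'\to X'$. This gives a homotopy $H'$ from $1$ to $wr$ over $X'$ which is constant
on $A$. Together, $H'$, the constant homotopy on $G$ and the identity of $B$ define a
map
\[
(B'\cup G)\times\Delta^1\cup B\times\{0\}\longrightarrow B
\]
over $X$. By Theorem~\ref{thm:model} it extends to a homotopy
$H\colon B\times\Delta^1\to B$ over $X$. The map $H_1$ is over $X$ and sends $B'$
into $A$, so it takes values in $G$. It is also the identity on $G$. Thus $G$ is a
deformation retract of $B$ over $X$, which proves both claims.
\end{proof}

\subsection{The universal fibration}
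Fix an inaccessible set $u$. A \emph{small family} over $X$ is a presheaf $A$ on the
category of simplices of $X$ whose values $A(x)$ belong to $u$. We also write
$A\to X$ for the projection from its total space. A \emph{small map} is a map with a
given isomorphism to such a projection.

The set $u$ contains $\N$ and is closed under dependent sums, dependent products and
bounded separation. The explicit formulas therefore show that $Ep$ is small when $p$
is, and that $G\to X$ in Proposition~\ref{prop:eep} is small when $A$ and $B$ are.

Following \cite{HS} and \cite[Section 2]{BF}, let $U_n$ be the set of pairs $(A,s)$,
where $A$ is a small family over $\Delta^n$ and $s$ is a rectifiable Kan fibration
structure on it. Reindexing makes $U$ a simplicial set. By
Proposition~\ref{prop:local}, maps $X\to U$ correspond naturally to such pairs over
$X$. The identity of $U$ corresponds to a small fibration
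$\pi\colon\widetilde U\to U$.

\begin{lemm}[Realignment]\label{lem:realign}
Let $m\colon X'\to X$ be a cofibration, $p\colon Y\to X$ a small fibration, and
$\chi'\colon X'\to U$ a map with an isomorphism $\chi'^*\pi\cong m^*p$. Then $\chi'$
extends to a map $\chi\colon X\to U$, and the isomorphism extends to
$\chi^*\pi\cong p$.
\end{lemm}
\begin{proof}
Let $\chi'$ correspond to $(A',s')$, and let $A$ be the family presenting $p$. Since
membership of $X'$ is decidable, we can replace $A(x)$ by $A'(x)$ for $x$ in $X'$ and
transport the simplicial action. So we may assume that $m^*A=A'$, and it remains to
extend $s'$ to a structure on $p$.

For horns over simplices of $X'$ use $s'$, and for the others use the given fillers
of $p$. For the rectifier, put $p'=m^*p$ and note that $R_{p'}=m^*R_p$. Consider the
cofibrations
\[
Y\subseteq Y\cup R_{p'}\subseteq R_p .
\]
The first is a pushout of $m^*Y\to R_{p'}$. This map and the composite $Y\to R_p$ are
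acyclic cofibrations, as we saw in Proposition~\ref{prop:char}. Hence the second
inclusion is acyclic too. The identity of $Y$ and the rectifier of $s'$ define a map
$Y\cup R_{p'}\to Y$ over $X$, which therefore extends to a rectifier for $p$.
\end{proof}

\begin{theo}\label{thm:fibrant}
The simplicial set $U$ is fibrant.
\end{theo}
\begin{proof}
Let $m\colon X'\to X$ be an acyclic cofibration and let $\chi'\colon X'\to U$
classify $p\colon A\to X'$. By Proposition~\ref{prop:eep} and
Lemma~\ref{lem:realign}, $\chi'$ extends to $X$ as soon as we find a small fibration
$B\to X$ and a weak equivalence $A\to m^*B$ over $X'$.

First let $m$ be a horn inclusion $\Lambda^n_k\to\Delta^n$, and let $F$ be the fibre
of $A$ over the vertex $k$. The map $\{k\}\to\Lambda^n_k$ is an acyclic cofibration,
so $F\to A$ is one by Corollary~\ref{cor:frob}. As $F$ is fibrant, there is a
retraction $r\colon A\to F$. The map $(p,r)\colon A\to\Lambda^n_k\times F$ is a weak
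equivalence, because its restriction to $F$ is one. So $B=\Delta^n\times F$ works.
This shows that $U\to1$ is a Kan fibration.

Now let $m$ be arbitrary. By the first case and Proposition~\ref{prop:E}(i), $EU$ is
fibrant. Hence $\eta_U\chi'$ extends to a map $\xi\colon X\to EU$. By the same
proposition $E\pi$ is a fibration, and it is small. Let $B\to X$ be its pullback
along $\xi$. Then
\[
m^*B\cong\chi'^*(E_U\widetilde U)\cong E_{X'}A,
\]
and $\eta_p\colon A\to E_{X'}A$ is a weak equivalence by
Proposition~\ref{prop:E}(ii).
\end{proof}

\section{A model of univalent type theory}\label{sec:model}

In this section we prove Theorem~\ref{thm:B}. Write
$U^0\subseteq U^1\subseteq\dots\subseteq U^\omega$ for the universes built from
$u_0,u_1,\dots,u_\omega$. A \emph{context} is a simplicial set, a \emph{type} over
$X$ is a map $X\to U^\omega$, and a \emph{term} is a section of the underlying
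family. Substitution is precomposition. This defines a category with families.

\subsection{Coherence}
The usual presheaf model \cite{Hof,MP} provides $\Sigma$, $\Pi$, $0$, $1$, $+$, $\N$
and $W$ as operations on families. They are strictly stable under reindexing and
preserve $u_i$-smallness. Their constructors and eliminators, with all their
equations, are available for arbitrary families. It remains to put fibration
structures on the resulting families, stably under substitution.

For this we use Voevodsky's method \cite{KL}. The possible arguments of a type former
over $X$ correspond naturally to maps $X\to\Gamma$, where $\Gamma_n$ is the set of
arguments over $\Delta^n$. For $\Pi$, for example, an argument is a type $A$ over $X$
together with a type over the total space of $A$. We take one fibration structure on
the resulting family over $\Gamma$, and define all others by pullback. This is
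strictly stable. It also preserves every $U^i$, since membership of $U^i$ depends
only on the underlying family. So we only need to prove that each type former
produces a fibration.

\subsection{Type formers}
For $1$ and $\Sigma$ this is clear, and for $\Pi$ it is Corollary~\ref{cor:frob}. A
finite or countable coproduct of fibrations over $X$ is a fibration. Indeed, horns
and the $Q\Delta^n$ are connected, so every horn and every pseudo-simplex lies in a
single summand. This takes care of $0$, $+$ and $\N$.

For identity types we use Swan's construction \cite{Swa16,CCHM}. Let $A$ be a type
over $X$, and let $c\colon A\to P_XA$ be the inclusion of the constant paths into the
object of fibrewise paths. By Theorem~\ref{thm:model}, $c$ is a weak equivalence and
$P_XA\to A\times_XA$ is a fibration. Put $\Id_A=M_c$ and $\mathsf{refl}=\lambda_c$.
Then $\Id_A\to A\times_XA$ is a fibration and $\mathsf{refl}$ is an acyclic
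cofibration.

As a family, $\Id_A(x,a,a')$ consists of a homotopy from $a$ to $a'$ over $x$ together
with a cofibrant sieve on which it is constant. This is strictly stable and preserves
smallness. The arguments of the eliminator are a type $A$, a type $C$ over $\Id_A$ and
a section of $C$ along $\mathsf{refl}$. They are again represented by a simplicial
set. We solve the lifting problem of $\mathsf{refl}$ against $C$ once, over this
simplicial set, and pull the solution back. The result is a stable eliminator with
the definitional computation rule.

The classical counterpart of the next result is in \cite{BM}.

\begin{prop}
If $f\colon B\to A$ and $A\to X$ are fibrations, then so is the W-type $W\to X$ of
$f$.
\end{prop}
\begin{proof}
The object $W$ is the initial algebra of the functor $TZ=f_*(B\times_XZ)$ on
simplicial sets over $X$. By Corollary~\ref{cor:frob}, $T$ preserves fibrations. As
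$TX=A$, the tower $X\leftarrow TX\leftarrow T^2X\leftarrow\cdots$ consists of
fibrations, so its limit $L\to X$ is a fibration. The functor $T$ preserves connected
limits, so $L\cong TL$. The algebra map $W\to L$ is monic, by induction on trees, and
identifies $W$ with the least subalgebra of $L$.

The isomorphism $L\cong TL$ gives maps $L\to A$ and
$\mathrm{ev}\colon L\times_AB\to L$. The \emph{children} of a simplex $t$ of $L$ are
the simplices $\mathrm{ev}(t\cdot\alpha,b)$. Thus $W$ is the least simplicial subset
that contains $t$ whenever it contains all children of $t$.

Call two simplices \emph{connected} if their vertices are joined by a zigzag of
edges. Zigzags lift along the Kan fibration $L\times_AB\to L$. So if $t'$ is connected
to $t$, then every child of $t'$ is connected to a child of $t$. Let $W'$ be the
simplicial subset of those $t$ such that every simplex connected to $t$ lies in $W$.
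Suppose that all children of $t$ lie in $W'$ and that $t'$ is connected to $t$. Then
all children of $t'$ lie in $W$, so $t'\in W$. Hence $t\in W'$. By minimality,
$W\subseteq W'$.

It follows that a simplex of $L$ with one vertex in $W$ lies in $W$. So $W\to L$ has
unique horn fillers. It also has a rectifier, because a pseudo-simplex of $W$ over a
simplex $t$ of $L$ must be $\eta_W(t)$. Thus $W\to L\to X$ is a fibration.
\end{proof}

Each $U^i$ with $i<\omega$ is $u_{i+1}$-small, and it is fibrant by
Theorem~\ref{thm:fibrant}. So it defines a closed type in $U^{i+1}$, whose terms over
$X$ are the types $X\to U^i$.

\subsection{Univalence}
We use the definitions $\isContr(F)=\Sigma_{c:F}\Pi_{y:F}\Id(c,y)$ and, for
$w\colon A\to B$,
\[
\isEquiv(w)=\Pi_{b:B}\,\isContr\big(\Sigma_{a:A}\Id(wa,b)\big).
\]

\begin{lemm}\label{lem:equiv}
Let $F$, $A$ and $B$ be types over $X$, and let $w\colon A\to B$ be a map over $X$.
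\begin{enumerate}[(i)]
\item If $\isContr(F)$ has a section, then $F\to X$ is acyclic. If $F\to X$ is
acyclic, then so is $\isContr(F)\to X$.
\item If $\isEquiv(w)$ has a section, then $w$ is a weak equivalence. If $w$ is a
weak equivalence, then $\isEquiv(w)\to X$ is acyclic.
\end{enumerate}
\end{lemm}
\begin{proof}
(i) A section of $\isContr(F)$ exhibits $X$ as a deformation retract of $F$, so
Lemma~\ref{lem:basic} applies. If $F\to X$ is acyclic, then so is the diagonal
$F\to F\times_XF$, and hence so is the fibration $\Id_F\to F\times_XF$. Acyclic
fibrations are preserved by $\Pi$ and $\Sigma$.

(ii) Let $F\to B$ be the type $\Sigma_{a:A}\Id(wa,b)$. The projection $F\to A$ is a
pullback of the acyclic fibration $\Id_B\to B$ given by the source. Its section
$a\mapsto(wa,a,\mathsf{refl})$ is therefore a weak equivalence, and the composite of
this section with $F\to B$ is $w$. So $w$ is a weak equivalence if and only if
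$F\to B$ is. Now apply (i) and Corollary~\ref{cor:frob}.
\end{proof}

Acyclic fibrations have sections, since every object is cofibrant. By (i) and
Corollary~\ref{cor:frob}, a dependent product of contractible types is contractible.
This implies function extensionality \cite[Section 4.9]{UF}.

\begin{theo}
For every $i<\omega$, the universe $U^i$ is univalent.
\end{theo}
\begin{proof}
By \cite[Theorem 5.8.2]{UF}, it suffices to show that the type
$\Sigma_{A:U^i}\Sigma_{w:A\to B}\isEquiv(w)$ is contractible in the context $B:U^i$.
By Lemma~\ref{lem:equiv}(i), it is enough to show that its projection to $U^i$ lifts
against every cofibration $m\colon X'\to X$.

A lifting problem consists of types $B\colon X\to U^i$ and $A'\colon X'\to U^i$, a map
$w'\colon A'\to m^*B$ and a section $e'$ of $\isEquiv(w')$. By
Lemma~\ref{lem:equiv}(ii), $w'$ is a weak equivalence. Proposition~\ref{prop:eep} and
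Lemma~\ref{lem:realign} give a type $A\colon X\to U^i$ extending $A'$ and a weak
equivalence $w\colon A\to B$ extending $w'$. Finally, $\isEquiv(w)\to X$ is an acyclic
fibration, so $e'$ extends along $m$.
\end{proof}

This completes the proof of Theorem~\ref{thm:B}.

\section{Effective Kan fibrations and excluded middle}\label{sec:lem}

By \cite[Section 12]{BF}, an effective Kan fibration structure amounts to a choice of
a \emph{negative} filler for each $\Lambda^n_k$-horn with $k<n$ and a \emph{positive}
filler for each $\Lambda^n_k$-horn with $k>0$, subject to certain equations. Each
equation says that a degeneracy $f\cdot s_j$ of a chosen filler $f$ is the chosen
filler of one of its own horns. We use the following facts.
\begin{enumerate}
\item[(E1)] The equations only prescribe fillers of dimension at least $2$. So they
hold automatically if such fillers are unique.
\item[(E2)] If $f$ is the negative filler of a $\Lambda^1_0$-horn, then $f\cdot s_1$
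is the negative filler of its $\Lambda^2_0$-horn, and $f\cdot s_0$ is the negative
filler of its $\Lambda^2_1$-horn. These are the two negative equations of lowest
dimension.
\item[(E3)] Effective Kan fibrations are closed under pullback and under pushforward
along effective Kan fibrations, and they include the maps $\tau_f$
\cite[Sections 3, 6 and 7]{BF}.
\item[(E4)] Under excluded middle for bounded formulas, every Kan fibration admits an
effective structure: one takes the degenerate filler whenever it exists
\cite[Section 12]{BF}.
\end{enumerate}
Throughout this section, $\varphi$ is an arbitrary bounded formula.

\subsection{Retracts}

\begin{prop}\label{prop:retract}
There is a retract $Y$ of an effective Kan complex such that, if $Y$ is an effective
Kan complex, then $\varphi\lor\neg\varphi$.
\end{prop}
\begin{proof}
Let $V$ be the quotient of $\{0,1\}$ in which $0=1$ if and only if $\varphi$ holds.
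Let $D$ be the quotient of $\{\iota_0,\iota_1,t\}$ in which distinct symbols are equal
if and only if $\varphi$ holds. Define a reflexive graph with vertex set $V$ and edge
set $(V\times V)\sqcup D$. Here $(v,v')$ goes from $v$ to $v'$, the edge $t$ goes from
$0$ to $1$, and $\iota_v$ is the degenerate edge at $v$. Let $Y$ be the $1$-coskeleton
of this graph, so that a map into $Y$ is a map of underlying reflexive graphs.

Any map $A\to Y$ extends along a cofibration $A\subseteq B$. Send the vertices outside
$A$ to $0$. Send an edge outside $A$ to $\iota_0$ if both its ends are outside $A$, and
to the appropriate element of $V\times V$ otherwise. This preserves degenerate edges.
Hence $Y$ is a retract of $M_{Y\to1}$, which is an effective Kan complex by (E3).

Suppose that $Y$ is an effective Kan complex, and let $f$ be the negative filler of
the $\Lambda^1_0$-horn given by the vertex $0$. Define edges $a\colon0\to1$ and
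$b\colon0\to0$ by
\[
a=(0,1),\ b=(0,0)\quad\text{if }f\in V\times V,\qquad\qquad
a=t,\ b=\iota_0\quad\text{if }f\in D.
\]
They form a $\Lambda^2_0$-horn. Let $g\colon1\to0$ be the third edge of its negative
filler. If $\varphi$ holds, then $a=b=f$, so the filler is $f\cdot s_1$ by (E2), and
$g\in D$. Conversely, an edge in $D$ can go from $1$ to $0$ only if $0=1$, that is,
only if $\varphi$ holds. So $\varphi$ is equivalent to the decidable statement
$g\in D$.
\end{proof}

\subsection{Fibrant bases}
Let $N$ be the one-dimensional simplicial set $0\to1\to2\to\cdots$. Let $X$ be its
quotient in which two $n$-simplices are identified if they are equal or $\varphi$
holds. To the vertex $[k]$ of $X$ assign the set
\[
F[k]=\{c\in\N\ :\ c\ge k\ \lor\ \varphi\},
\]
which does not depend on the representative $k$. Define $p\colon Y\to X$ by letting an
$n$-simplex of $Y$ be a simplex $x\in X_n$ together with numbers $c_0,\dots,c_n$, where
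$c_j$ lies in the set assigned to the $j$th vertex of $x$.

Horns of dimension at least $2$ contain all vertices, so they have unique fillers.
Over any edge of $X$, fill the $\Lambda^1_0$-horn $c$ by $(c,c+1)$ and the
$\Lambda^1_1$-horn $c$ by $(c,c)$. This is possible because every edge of $N$ goes from
some $k$ to $k$ or to $k+1$. By (E1), $p$ is an effective Kan fibration.

\begin{prop}\label{prop:key}
Suppose there are an effective Kan complex $K$, a Kan fibration $q\colon Z\to K$, a map
$\chi\colon X\to K$, and maps $i\colon Y\to\chi^*Z$ and $r\colon\chi^*Z\to Y$ over $X$.
Then $\varphi\lor\neg\varphi$.
\end{prop}
\begin{proof}
For a vertex $z$ of $K$, let $\ell(z)$ be the negative filler of the
$\Lambda^1_0$-horn $z$. For consecutive edges $e,e'$ of $K$, let $e*e'$ be the third
edge of the negative filler of the $\Lambda^2_1$-horn they form. By (E2),
\begin{equation}\label{eq:unit}
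(z\cdot s_0)*\ell(z)=\ell(z).
\end{equation}
Let $z_k=\chi[k]$, and let $e_k$ be the image in $K$ of the edge $k\to k+1$. Put
\[
w_k=e_0*(e_1*(\cdots*(e_{k-1}*\ell(z_k))\cdots)).
\]
This is an edge from $z_0$ to the target of $\ell(z_k)$.

Start with the vertex $i([0],0)$, which lies over $z_0$. Using the chosen fillers of
$q$, transport it forwards along $w_k$ and then backwards along $\ell(z_k)$. The result
lies over $z_k$, so it defines a vertex of $\chi^*Z$ over $[k]$. Applying $r$ gives a
number $c_k\in F[k]$.

If $\varphi$ holds, then $X$ is a point. In that case $z_k=z_0$ and every $e_k$ is
degenerate, so $w_k=\ell(z_0)$ by \eqref{eq:unit}. Hence $\varphi$ implies $c_k=c_0$
for all $k$. Now take $k=c_0+1$. Since $c_k\in F[k]$, either $\varphi$ holds or
$c_k>c_0$, and the latter implies $\neg\varphi$.
\end{proof}

\begin{coro}\label{cor:V}
Let $u$ be inaccessible. If the base of the universal $u$-small effective Kan
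fibration is an effective Kan complex, then $\varphi\lor\neg\varphi$ holds for every
$\varphi$ whose truth value $\{0:\varphi\}$ belongs to $u$.
\end{coro}
\begin{proof}
For such $\varphi$ the map $p$ is small, so it is a pullback of the universal
fibration. Apply Proposition~\ref{prop:key}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
Assume (a). By (E4) and Proposition~\ref{prop:classical}, the same maps admit the
structure of a Kan fibration, an effective Kan fibration and a rectifiable Kan
fibration. So (b) and (d) follow from Theorem~\ref{thm:model}. For (c), let $A\to C$ be
a fibration. Take an acyclic cofibration $j\colon C\to K$ with $K$ fibrant, and factor
$A\to K$ as an acyclic cofibration followed by a fibration $B\to K$. The map
$A\to j^*B$ is a weak equivalence by Corollary~\ref{cor:frob} and 2-out-of-3. So
Proposition~\ref{prop:eep} extends $A$ to a fibration over $K$.

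The implication from (b) to (a) is Proposition~\ref{prop:retract}, and that from (c) to
(a) follows from Proposition~\ref{prop:key}.

Finally, assume (d). For the rest of the proof, all homotopical terms refer to the
model structure in (d). If a fibration $q\colon Z\to K$ is a retract of an effective
Kan fibration, we can pull the latter back to $K$. So $q$ is a retract over $K$ of an
effective Kan fibration $q'\colon Z'\to K$.

We claim that the pullback along $q$ of an acyclic cofibration $j$ with codomain $K$ is
an acyclic cofibration. It is a retract of the pullback along $q'$, so it suffices to
lift the latter against every effective Kan fibration $g$. After pulling $g$ back to
$Z'$, such a problem transposes to a lifting problem of $j$ against $q'_*g$. This has a
solution by (E3), which proves the claim.

Now let $p\colon Y\to X$ be the map defined before Proposition~\ref{prop:key}. Take an
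acyclic cofibration $j\colon X\to K$ with $K$ fibrant. Factor $jp$ as an acyclic
cofibration $Y\to Z$ followed by a fibration $q\colon Z\to K$. By the claim and
2-out-of-3, the induced map $i\colon Y\to j^*Z$ is a weak equivalence. It is a
cofibration, since $Y\subseteq j^*Z\subseteq Z$ and $Y$ is decidable in $Z$. Lifting $i$
against $p$ gives a map $r\colon j^*Z\to Y$ over $X$.

The object $K$ is a retract of an effective Kan complex $K'$. Proposition~\ref{prop:key}
applies to the composite $X\to K\to K'$ and the pullback of $q$ along the retraction
$K'\to K$. Hence (a) holds. \qed

\section{Conclusion}

\subsection{Properties of rectifiable Kan fibrations}
Rectifiable Kan fibrations have all four properties in the main theorem of \cite{BF}.
They also belong to a model structure presenting the constructive Kan--Quillen homotopy
theory, and they interpret the type formers of Voevodsky's model together with a
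hierarchy of univalent universes. The complex in Proposition~\ref{prop:retract} is
rectifiable, so one cannot prove constructively that rectifiable Kan fibrations are
effective.

\subsection{Directions for future research}
We have not shown that the factorisation into an acyclic cofibration and a fibration
can be made algebraic. The objects $Q\Delta^n$ are infinite, so the finitary small
object argument does not apply directly. We have also not treated higher inductive
types. For these it may help that $p\mapsto R_p$ replaces a Kan fibration by a weakly
equivalent rectifiable one, stably under pullback and without increasing its size.

\end{document}
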